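\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Om}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Auteq}{Auteq}
\numberwithin{equation}{section}

\title{Rigidity and classification of closed symplectic mapping tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

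\begin{document}
\begin{abstract}
We show that the closed symplectic mapping tori of $\phi$ and $\phi'$ are symplectomorphic over the homotopy type of the base torus, for some area of the base, if and only if $\phi$ and $\phi'$ become conjugate up to Hamiltonian isotopy on compact sets after multiplication by $T^*S^1$. The same stable conjugacy class of the monodromy is a symplectic invariant of flat bundles over any closed surface of positive genus. We deduce a complete classification up to symplectomorphism of a large family of $K3$ bundles, all diffeomorphic to products. We also deduce that the symplectomorphism problem is algorithmically undecidable on a fixed closed $6$-manifold, within a fixed cohomology class and a fixed deformation class of symplectic forms.
\end{abstract}
\maketitle
\tableofcontents
\parskip0.6em
\parindent0em

\section{Introduction}\label{sec:intro}

\subsection{Motivation from symplectic geometry}
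Let $(M^{2n},\omega)$ be a closed connected symplectic manifold, and let $\phi\in\Symp(M)$. Write $Z=T^*S^1=\R\times\R/\Z$, with coordinates $(p,\theta)$ and form $dp\wedge d\theta$, and let $t_a$ be the translation $p\mapsto p+a$. For $A>0$, the closed symplectic mapping torus is
\begin{equation}
T_\phi(A):=(Z\times M)/\langle t_A\times\phi\rangle .
\end{equation}
It fibers over the torus $T^2(A)=Z/\langle t_A\rangle$ of area $A$. The basic problem is to decide when two such manifolds are symplectomorphic. Topology is of no use when $\phi$ is smoothly isotopic to the identity, and a symplectomorphism of total spaces need not carry any fiber to a fiber.

The known approach goes through flux. Translation along the base lifts to a symplectic flow on $T_\phi(A)$, and one asks whether this flow closes up modulo Hamiltonian isotopy. Seidel \cite{flux} turns this into a categorical invariant, with which he separates particular mapping tori, and blowups built from them, from their untwisted counterparts. Kartal \cite{kartal,kartal2} treats the open analogue, where $M$ is Weinstein and the base is punctured. Under assumptions on the Hochschild cohomology of the fiber, he shows that the wrapped Fukaya category detects whether $\phi$ acts trivially on that of $M$. He conjectures that it also detects the order of $\phi$ and, for two commuting monodromies, the group they generate.

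Flux records which powers of the monodromy are trivial, so it does not separate two monodromies of infinite order. Over a base of higher genus there is no translation to follow. In this paper we use a different, geometric argument, which recovers the whole monodromy representation up to a stable form of conjugacy.

\subsection{Stable maps and the statement of the main theorems}
\begin{defn}\label{defn:stable}
A \textbf{stable map} from $M$ to $M'$ is a symplectomorphism $e:Z\times M\to Z\times M'$ with $e^*[d\theta]=[d\theta]$. Two stable maps $e,e'$ are \textbf{equivalent} if for every compact $K\subset Z\times M$ there is a compactly supported Hamiltonian diffeomorphism $h$ with $he=e'$ near $K$. The equivalence classes form a set $\St(M,M')$.
\end{defn}
These sets form a groupoid under composition, and we put $\St(M)=\St(M,M)$. The assignment $\phi\mapsto[\phi]:=[1_Z\times\phi]$ is a homomorphism $\Symp(M)/\Ham(M)\to\St(M)$. We call $\phi\in\Symp(M)$ and $\phi'\in\Symp(M')$ \textbf{stably conjugate} if $e[\phi]e^{-1}=[\phi']$ for some $e\in\St(M,M')$.

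A symplectomorphism $T_\phi(A)\to T_{\phi'}(A)$ is \textbf{marked} if it preserves the classes $[dp]$ and $[d\theta]$, that is, if it commutes up to homotopy with the projections to $T^2(A)$. For simply connected fibers, unmarked symplectomorphisms are treated in Corollary \ref{cor:unmarked}.

\begin{thm}\label{thm:tori}
Let $M,M'$ be closed connected symplectic manifolds, $\phi\in\Symp(M)$ and $\phi'\in\Symp(M')$. The following are equivalent:
\begin{enumerate}[label=(\alph*)]
\item there is a marked symplectomorphism $T_\phi(A)\to T_{\phi'}(A)$ for some $A$;
\item there is one for every sufficiently large $A$;
\item $\phi$ and $\phi'$ are stably conjugate.
\end{enumerate}
\end{thm}

More generally, let $\Sigma$ be a closed surface of genus $g\geq1$ with an area form, and let $\rho:\pi_1(\Sigma)\to\Symp(M)$ be a homomorphism. The product form descends to the flat bundle
\begin{equation}
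X_\rho:=(\tilde\Sigma\times M)/\pi_1(\Sigma).
\end{equation}
A symplectomorphism $X_\rho\to X_{\rho'}$ \textbf{covers} an isomorphism $\alpha:\pi_1(\Sigma)\to\pi_1(\Sigma')$ if the induced map of fundamental groups descends to $\alpha$. When the fibers are simply connected, every symplectomorphism covers some $\alpha$.

\begin{thm}\label{thm:rigidity}
Suppose a symplectomorphism $X_\rho\to X_{\rho'}$ covers $\alpha$. Then $\alpha$ is induced by an orientation preserving diffeomorphism, and there is $e\in\St(M,M')$ such that
\begin{equation}
e\,[\rho(\gamma)]\,e^{-1}=[\rho'(\alpha(\gamma))]\qquad\text{for all }\gamma\in\pi_1(\Sigma).
\end{equation}
\end{thm}

These statements are useful because Floer theory survives multiplication by $T^*S^1$. We give two applications in which topology and Gromov--Witten invariants give no information. Call $X_\rho$ a \textbf{fake product} if it is symplectomorphic to $(\Sigma\times M,\Omega)$, where $\Omega$ is cohomologous to the product form and is joined to it by a path of symplectic forms. (The product itself is allowed.)

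\begin{thm}\label{thm:undecidable}
There are a surface $\Sigma$, a symplectic $K3$ surface $M$, and homomorphisms $\rho_*,\rho_1,\rho_2,\dots:\pi_1(\Sigma)\to\Symp(M)$ such that:
\begin{enumerate}
\item $\rho_j$ sends the generators of $\pi_1(\Sigma)$ to words in four fixed symplectomorphisms, and these words are computable from $j$;
\item $X_{\rho_*}$ and all the $X_{\rho_j}$ are fake products;
\item no algorithm decides, given $j$, whether $X_{\rho_j}$ is symplectomorphic to $X_{\rho_*}$.
\end{enumerate}
The last assertion remains true after multiplying all the manifolds by a standard torus $T^{2k}$.
\end{thm}

For the second application, let $M$ be a mirror quartic or a mirror double plane with an ambient-irrational K\"ahler form, in the sense of Sheridan and Smith \cite{SS}. Let $\Gamma\subset\pi_0\Symp(M)$ be the monodromy group of its complex moduli space, and let $\Gamma_0\subset\Gamma$ be the subgroup acting trivially on cohomology. The group $\Gamma_0$ is free of infinite rank, with a basis of squared Dehn twists. Choosing these twists gives a homomorphism $\Gamma_0\to\Symp(M)$, so that each $\rho:\pi_1(\Sigma)\to\Gamma_0$ defines a flat bundle.

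\begin{thm}\label{thm:k3}
Let $M$ be as above, and let $\Sigma$ have any genus $g\geq1$ and any area. For $\rho,\rho':\pi_1(\Sigma)\to\Gamma_0$, the manifolds $X_\rho$ and $X_{\rho'}$ are fake products. They are symplectomorphic if and only if
\begin{equation}
\rho'\circ\alpha=c\,\rho\,c^{-1}
\end{equation}
for some $c\in\Gamma$ and some automorphism $\alpha$ induced by an orientation preserving diffeomorphism of $\Sigma$.

Moreover, if $\phi,\phi'$ represent elements of infinite order in $\Gamma$ and $A>0$, then $T_\phi(A)$ and $T_{\phi'}(A)$ are symplectomorphic if and only if $\phi'$ is conjugate to $\phi^{\pm1}$ in $\Gamma$.
\end{thm}

\subsection{Sketch of the proof}
The universal cover of $\Sigma$ is symplectomorphic to $\R^2$. Hence a symplectomorphism of flat bundles lifts to an equivariant symplectomorphism $F:\R^2\times M\to\R^2\times M'$. Every compact subset of $\R^2\times M$ is displaceable, so one might expect $F$ to carry little information. However, the complement of $\{0\}\times M$ is half of $Z\times M$. We restrict $F$ to wide annuli far from the origin and translate them back to the center of $Z$. The resulting embeddings agree up to Hamiltonian isotopy, and a back-and-forth argument assembles them into a stable map. The deck transformations of $\R^2$ act trivially in this limit, so only their action on the fiber remains. This proves Theorem \ref{thm:rigidity}. In the other direction, a stable conjugacy can be made periodic once there is enough room, which proves Theorem \ref{thm:tori}.

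For the applications we study the Lagrangians $S^1\times L\subset T^2\times M$. Their Floer theory depends only on a neighborhood of $S^1\times M$. This shows that a certain product of two free groups embeds in $\St(M)$, and Theorem \ref{thm:undecidable} follows from the undecidability of the generation problem in that product. When $M$ has a mirror $K3$ surface, we show further that a stable conjugacy induces a conjugacy on the Fukaya category of $M$ itself. This gives Theorem \ref{thm:k3}.

\begin{rk}
Several of these devices have classical models. Making a map periodic is analogous to the torus trick and to wrapping up \cite{kirby,siebenmann}. The back-and-forth argument is of the kind introduced by Mazur; see \cite{courte} for a use of such infinite constructions in symplectic topology. Confining curves by the open mapping theorem is as in \cite{BC}. Splitting off a smooth subcategory is the mechanism behind automatic generation \cite{ganatra}. For $\phi'=1$, the implication (a)$\Rightarrow$(c) is essentially the flux argument of \cite[Section 1.1]{kartal}.
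\end{rk}

\subsection{Outline}
Section \ref{sec:infinity} associates a stable map to a symplectomorphism of $\R^2\times M$. Section \ref{sec:main} proves Theorems \ref{thm:tori} and \ref{thm:rigidity}, and Section \ref{sec:fake} gives a criterion for being a fake product. None of these sections uses holomorphic curves. Section \ref{sec:fukaya} relates stable maps to Fukaya categories, and Section \ref{sec:applications} proves Theorems \ref{thm:undecidable} and \ref{thm:k3}.

\subsection{Further applications and related results}
\begin{cor}\label{cor:unmarked}
Let $M$ and $M'$ be closed and simply connected.
\begin{enumerate}
\item Suppose $[\phi]\in\St(M)$ is trivial or has infinite order. Then $T_\phi(A)$ and $T_{\phi'}(A)$ are symplectomorphic for some $A$ if and only if $\phi'$ is stably conjugate to $\phi$ or to $\phi^{-1}$.
\item $\R^2\times M$ and $\R^2\times M'$ are symplectomorphic if and only if $T^2(A)\times M$ and $T^2(A)\times M'$ are symplectomorphic for all large $A$.
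\end{enumerate}
\end{cor}
In genus one, Theorem \ref{thm:rigidity} says that the subgroup of $\St(M)$ generated by two commuting monodromies is an invariant up to conjugacy. This is a closed, geometric counterpart of the conjectures in \cite{kartal}.

Cohomologous and deformation equivalent forms that are not symplectomorphic go back to McDuff \cite{mcduff}, and simply connected examples appear in \cite{flux}. Undecidability results for open symplectic manifolds are due to Seidel \cite{biased} and McLean \cite{mclean}; they use symplectic cohomology. Keating \cite{keating} finds subgroups with unsolvable decision problems in symplectic mapping class groups of Weinstein manifolds. To our knowledge, Theorem \ref{thm:undecidable} is the first undecidability result for symplectic forms on a fixed closed manifold.

We do not know whether $\Symp(M)/\Ham(M)\to\St(M)$ is always injective, or whether Theorem \ref{thm:tori}(b) holds for every $A$. For the monodromies in Theorem \ref{thm:k3}, neither the stabilization nor the large area is needed.

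\subsection*{Notational remarks}
Fibers are closed and connected. We write $\Omega$ for the product form on $Z\times M$ or $\R^2\times M$, and $t_a$ also for $t_a\times1_M$. A \textbf{slab} is a set $\{|p|\leq r\}\subset Z\times M$. For symplectic embeddings $u,u'$ into $Z\times M'$, defined near a compact set $K$, we write $u\approx_Ku'$ if $hu=u'$ near $K$ for some compactly supported Hamiltonian diffeomorphism $h$. Here ``compactly supported'' always refers to the generating Hamiltonian. The free group of rank $r$ is $\mathsf F_r$.

\section{The stable map at infinity}\label{sec:infinity}

\subsection{Two preliminary lemmas}
Let $u_s:U\to W$ be a smooth family of open symplectic embeddings, with $U$ connected and $s$ in a compact interval. Let $\xi_s$ be the velocity field on $u_s(U)$. The family is an \textbf{exact isotopy} if the closed forms $u_s^*(\iota_{\xi_s}\Omega)$ are exact. We will use the usual extension lemma.

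\begin{lem}\label{lem:extension}
If $u_s$, $s\in[0,1]$, is an exact isotopy and $K\subset U$ is compact, there is a Hamiltonian isotopy $h_s$, compactly supported in $\bigcup_su_s(U)$, with $h_su_0=u_s$ near $K$.
\end{lem}
\begin{proof}
Choose primitives $H_s$ that vanish at a base point, and a compactly supported function $\chi$ on $U$ that equals $1$ near $K$. Take the flow of $(\chi H_s)\circ u_s^{-1}$, extended by zero.
\end{proof}

Identify $\R^2\setminus\{0\}$ symplectically with $\{p>0\}\subset Z$ by $p=\pi|z|^2$ and $\theta=\arg(z)/2\pi$. Let $F:\R^2\times M\to\R^2\times M'$ be a symplectomorphism. As the fibers are compact, there is $c>0$ such that $F$ and $F^{-1}$ both map $\{p>c\}$ into $\{p>0\}$. Call $F$ \textbf{admissible} if $F^*[d\theta]=[d\theta]$ on $\{p>c\}$. This does not depend on $c$, and admissible maps are closed under composition and inversion.

\begin{lem}\label{lem:sign}
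A stable map takes the end $p\to+\infty$ to the end $p\to+\infty$. If $F$ is as above and $F^*[d\theta]=\pm[d\theta]$ on $\{p>c\}$, then the sign is $+$.
\end{lem}
\begin{proof}
Orient a level set $S=\{p=r\}$ as the boundary of $\{p\leq r\}$, and orient a level set $S'$ in the target in the same way. The closed form $d\theta\wedge\Omega^n$ has positive integral over $S$ and over $S'$. A stable map $e$ preserves the class of this form and the orientation. Moreover $e(S)$ is homologous to $S'$ or to $-S'$, according to whether $e$ preserves or exchanges the ends. This proves the first claim. For large $r$, the hypersurface $F(S)$ bounds a compact region containing $\{0\}\times M'$, so it is homologous to $S'$ in $\{p>0\}$. Integrating the same form proves the second.
\end{proof}

\subsection{The construction}
Let $F$ be admissible. Put
\begin{equation}
F_a:=t_{-a}Ft_a:\{p>c-a\}\longrightarrow Z\times M'.
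\end{equation}
The velocity field of this family is $(F_a)_*\partial_p-\partial_p$. Since $\iota_{\partial_p}\Omega=d\theta$, the associated closed form on the domain is $d\theta-F_a^*d\theta$, which is exact. By Lemma \ref{lem:extension},
\begin{equation}\label{eq:slide}
F_a\approx_KF_b\qquad\text{whenever }K\subset\{p>c-a\}\text{ and }b\geq a.
\end{equation}

\begin{prop}\label{prop:infinity}
There is a stable map $e$, unique up to equivalence, such that $e\approx_KF_a$ for all $a$ and all compact $K\subset\{p>c-a\}$. Its class $F_\infty\in\St(M,M')$ satisfies $(F'F)_\infty=F'_\infty F_\infty$.
\end{prop}
\begin{proof}
Uniqueness follows from the definition of equivalence. Put $G=F^{-1}$. An embedding $u$, defined near a slab $K$, is \emph{of type $F$} if $u\approx_KF_a$ for large $a$. We claim the following: if $u$ is of type $F$, and $K'$ is a slab containing $u(K)$ in its interior, then there is an embedding $v$ of type $G$, defined near $K'$, with $vu=1$ near $K$.

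Choose $a$ so large that $t_a(K)$ and $Ft_a(K)$ lie in $\{p>c\}$. Write $u=h_1F_a$ near $K$, where $h_s$ is a compactly supported Hamiltonian isotopy. Then $F_a(K)$ lies in the domain of $G_s$ for all $s\geq a$, and $G_aF_a=1$ near $K$. Now choose $b\geq a$ such that $\{p>c-b\}$ contains $K'$ and the support of $h_s$. The families
\begin{equation}
G_sF_a\quad(a\leq s\leq b),\qquad G_bh_sF_a\quad(0\leq s\leq1)
\end{equation}
are exact isotopies of a neighborhood of $K$. Together they join the inclusion to $G_bu$. By Lemma \ref{lem:extension}, there is a compactly supported Hamiltonian diffeomorphism $k$ with $kG_bu=1$ near $K$. Then $v=kG_b$ proves the claim.

Apply the claim alternately to $F$ and to $G$. We obtain exhaustions by slabs $K_i\subset Z\times M$ and $K_i'\subset Z\times M'$, and embeddings
\begin{equation}
K_1\xrightarrow{u_1}K_1'\xrightarrow{v_1}K_2\xrightarrow{u_2}K_2'\xrightarrow{v_2}\cdots
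\end{equation}
in which each composite of two consecutive arrows is the inclusion. In particular, $u_{i+1}$ extends $u_i$ and $v_{i+1}$ extends $v_i$. Their unions are mutually inverse symplectomorphisms. Let $e=\bigcup u_i$. Each $u_i$ is of type $F$, so $e$ preserves $[d\theta]$, and it has the required property by (\ref{eq:slide}).

Finally, let $e'$ represent $F'_\infty$, and fix $K$. For large $a$, the compact set $F_a(K)$ lies in the domain of $F'_a$, so $e'\approx_{F_a(K)}F_a'$. Therefore
\[
e'e\approx_Ke'F_a\approx_KF'_aF_a=(F'F)_a.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:split}
If $\gamma\in\Symp(\R^2)$ and $\phi\in\Symp(M)$, then $(\gamma\times\phi)_\infty=[\phi]$.
\end{lem}
\begin{proof}
There is a smooth path $\gamma_s$ in $\Symp(\R^2)$ from the identity to $\gamma$. Indeed, after a translation we may assume $\gamma(0)=0$; the maps $s^{-1}\gamma(sz)$ join $\gamma$ to its derivative; and $SL_2(\R)$ is connected. Since $\R^2$ is simply connected, the path is Hamiltonian. The set $\bigcup_s\gamma_s^{-1}(0)$ is compact. Hence, given a slab $K$, the maps $t_{-a}(\gamma_s\times\phi)t_a$ are defined near $K$ for all $s$ once $a$ is large. They form an exact isotopy from $1_Z\times\phi$ to $(\gamma\times\phi)_a$, and Lemma \ref{lem:extension} applies.
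\end{proof}

\section{Recovering the monodromy and the proof of the classification}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:rigidity}]
By Moser's theorem, the area form of $\Sigma$ comes from a metric of constant nonpositive curvature. Geodesic polar coordinates, with the radius reparametrized by area, identify $\tilde\Sigma$ symplectically with $\R^2$. Do the same for $\Sigma'$. The given symplectomorphism lifts to $F:\R^2\times M\to\R^2\times M'$ satisfying
\begin{equation}\label{eq:equivariance}
F\circ(\gamma\times\rho(\gamma))=(\alpha(\gamma)\times\rho'(\alpha(\gamma)))\circ F.
\end{equation}
Realize $\alpha$ by a diffeomorphism $\Sigma\to\Sigma'$, with $\alpha$-equivariant lift $f:\R^2\to\R^2$. Write $\mathrm{pr}$ for the projections to $\R^2$. The maps $\mathrm{pr}\circ F$ and $f\circ\mathrm{pr}$ are both $\alpha$-equivariant. As $X_\rho$ is compact, they are a bounded distance apart in the metric of $\tilde\Sigma'$, and the geodesic homotopy between them is proper. Hence $F^*[d\theta]=\pm[d\theta]$ near infinity, where the sign records whether $f$ preserves orientation. By Lemma \ref{lem:sign}, $f$ preserves orientation and $F$ is admissible. Apply Proposition \ref{prop:infinity} and Lemma \ref{lem:split} to (\ref{eq:equivariance}), and take $e=F_\infty$.
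\end{proof}

For the converse we make a stable map periodic. From now on, $K$ denotes the slab $\{|p|\leq1\}$, which we also regard as a subset of $T_\phi(A)$ when $A>2$.

\begin{prop}\label{prop:wrap}
Let $e$ be a stable map whose class conjugates $[\phi]$ to $[\phi']$. For every large $A$, there is a symplectomorphism $\bar e:T_\phi(A)\to T_{\phi'}(A)$ that is induced by $e$ on $K$ and is marked.
\end{prop}
\begin{proof}
Put $e'=(1\times\phi')e(1\times\phi)^{-1}$ and $U=\{|p|<2\}$. By assumption, there is a compactly supported Hamiltonian isotopy $h_s$ with $h_1e=e'$ on $U$. Choose $m$ with $e(U)\subset\{p<m\}$. By Lemma \ref{lem:sign}, there is $a_0>0$ with $et_a(U)\subset\{p>m\}$ for all $a\geq a_0$. Consider the embeddings of $t_A(U)$ given by
\begin{equation}\label{eq:wrapfamilies}
t_{A-a}\,e\,t_{a-A}\quad(A\geq a\geq0),\qquad t_A\,h_s\,e\,t_{-A}\quad(0\leq s\leq1).
\end{equation}
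Both are exact isotopies, the first because $e^*[d\theta]=[d\theta]$. Together they join $e$ to $t_Ae't_{-A}$.

For large $A$, all the images in (\ref{eq:wrapfamilies}) lie in $\{p>m\}$. For the first family the image is $t_{A-a}et_a(U)$. When $a\geq a_0$, the claim holds by the choice of $a_0$. The remaining images, in both families, lie in translates of a fixed compact set by at least $A-a_0$.

Lemma \ref{lem:extension} now gives a Hamiltonian diffeomorphism $k$, supported in $\{p>m\}$, such that $e_0=ke$ equals $t_Ae't_{-A}$ near $t_A(K)$. On $U$ we have $e_0=e$. Writing $D=t_A\times\phi$ and $D'=t_A\times\phi'$, we conclude that
\begin{equation}\label{eq:periodic}
e_0D=D'e_0\qquad\text{near }K.
\end{equation}
The hypersurface $S=e(\{p=0\})$ separates the two ends. It lies below the level $m$, while $D'(S)$ lies above it. So the region between them, which is $e_0(\{0\leq p\leq A\})$, is a fundamental domain for $D'$. By (\ref{eq:periodic}), the restriction of $e_0$ to $\{0\leq p\leq A\}$ descends to a symplectomorphism $\bar e$, induced by $e$ on $K$.

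By construction $\bar e$ lifts equivariantly to the infinite cyclic covers, so it preserves $[dp/A]$. The lift agrees with $e$ on $K$, so the integral class $\bar e^*[d\theta]-[d\theta]$ vanishes on the cover. It is therefore an integer multiple of $[dp/A]$. To remove it, precompose with a map $(p,\theta,x)\mapsto(p,\theta+\beta(p),x)$, where $\beta:[0,A]\to\R$ is $0$ near $[0,1]$ and is a suitable integer near $[A-1,A]$. This is a symplectomorphism of $T_\phi(A)$ which is the identity on $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tori}]
The mapping torus is the flat bundle over $T^2(A)$ with monodromies $\phi$ and $1$. A marked symplectomorphism covers the identity of $\Z^2$. Hence (a)$\Rightarrow$(c) is a case of Theorem \ref{thm:rigidity}. Proposition \ref{prop:wrap} gives (c)$\Rightarrow$(b), and (b)$\Rightarrow$(a) is immediate.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:unmarked}]
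(1) If the mapping tori are symplectomorphic, Theorem \ref{thm:rigidity} shows that the cyclic groups generated by $[\phi]$ and $[\phi']$ are conjugate. Under our assumption, the only generators of the first group are $[\phi]^{\pm1}$. The converse follows from Theorem \ref{thm:tori}, since $(p,\theta)\mapsto(-p,-\theta)$ identifies $T_\phi(A)$ with $T_{\phi^{-1}}(A)$.

(2) The class $[d\theta]$ generates $H^1(\{p>c\};\Z)$. So every symplectomorphism $\R^2\times M\to\R^2\times M'$ is admissible, by Lemma \ref{lem:sign}. Apply Proposition \ref{prop:infinity}, and then Proposition \ref{prop:wrap} with $\phi=\phi'=1$. For the converse, pass to universal covers.
\end{proof}

\section{Fake products}\label{sec:fake}
In this section $M$ is simply connected.

\begin{lem}\label{lem:moser}
The symplectomorphism type of $X_\rho$ is unchanged by
\begin{enumerate}
\item conjugating $\rho$ by an element of $\Symp(M)$;
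\item precomposing $\rho$ with an automorphism induced by an orientation preserving diffeomorphism of $\Sigma$;
\item deforming $\rho$ through a smooth path of homomorphisms.
\end{enumerate}
\end{lem}
\begin{proof}
The first claim is clear. For the second, make the diffeomorphism area preserving by Moser's theorem. For the third, $H^1(M;\R)=0$ gives an exact sequence
\[
H^2(\Sigma;\R)\to H^2(X_\rho;\R)\to H^2(M;\R).
\]
Thus the class of the symplectic form is determined by its restriction to a fiber and by the total volume. Both are constant along the path, so Moser's theorem applies again.
\end{proof}

Now let $\dim M=4$, and let $\tau_V$ be the Dehn twist along a Lagrangian sphere $V$. We use the following result of Seidel \cite[Section 1]{lectures}. There are smooth families of symplectic forms $\omega^s$ and of maps $\chi^s\in\Symp(M,\omega^s)$, for small $s\geq0$, such that $\omega^0=\omega$, $\chi^0=\tau_V^2$, and $\chi^s$ is isotopic to the identity in $\Symp(M,\omega^s)$ for $s>0$. In particular, $\tau_V^2$ acts trivially on cohomology.

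\begin{lem}\label{lem:fake}
Suppose $\rho$ factors through a homomorphism $\mathsf F_r\to\Symp(M)$ that sends each generator to a product of squared Dehn twists and their inverses. Then $X_\rho$ is a fake product.
\end{lem}
\begin{proof}
Let $\psi_1,\dots,\psi_r$ be the images of the generators, and suppose $\psi_1=\tau_V^{\pm2}\psi$, where $\psi$ is a shorter product. Take $\omega^s$ and $\chi^s$ as above. The maps $\psi,\psi_2,\dots,\psi_r$ act trivially on cohomology. By Moser's theorem they extend to families $\psi^s,\psi_2^s,\dots,\psi_r^s$ preserving $\omega^s$, for $0\leq s\leq s_0$ and some $s_0>0$.

Consider the flat bundles with fiber $(M,\omega^s)$ defined by $((\chi^s)^{\pm1}\psi^s,\psi_2^s,\dots,\psi_r^s)$. Increase $s$ from $0$ to $s_0$, isotope $\chi^{s_0}$ to the identity, and then decrease $s$ to $0$ without this factor. This is a path of symplectic manifolds fibered over $\Sigma$, along which one squared twist has been deleted. Repeating the process, we reach the product.

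Trivialize the resulting bundle over $\Sigma\times[0,1]$, using the given identification with $M$ over the base point of $\Sigma$. This presents $X_\rho$ as $\Sigma\times M$ with a form that is joined to the product form by a path of symplectic forms. The two forms have the same restriction to a fiber and the same volume, so they are cohomologous.
\end{proof}

\section{Stable maps and Fukaya categories}\label{sec:fukaya}

\subsection{Review of the Fukaya category}
We need Floer theory only on products of a $K3$ surface with tori. Such a manifold $X$ has $c_1(X)=0$, and we grade it using the constant trivializations on the tori. We use the version of the Fukaya category $\cF(X)$ from \cite[Section 8]{quartic}, \cite[Section 3]{flux} and \cite{SS}, which is defined by classical transversality methods over the Novikov field $\Lambda$ with complex coefficients.

An object, or brane, is a closed graded spin Lagrangian $L$ together with an almost complex structure $J_L$. One requires that there be no nonconstant $J_L$-holomorphic discs with boundary on $L$, and no nonconstant $J_L$-holomorphic spheres meeting $L$. Perturbation data restrict to $J_L$ along boundary components labelled by $L$. Symplectomorphisms transport $J_L$ along with $L$, and products of branes carry the product structure. We write $D^\pi\cF(X)$ for the split-closed derived category, and we use the following known facts.

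\begin{enumerate}[label=\textbf{F.\arabic*}]
\item\label{F1} Graded symplectomorphisms act on $\cF(X)$. A Hamiltonian diffeomorphism, graded by its isotopy, acts by a functor isomorphic to the identity \cite{flux,book}.
\item\label{F2} For $P,Q\in D^\pi\cF(X)$, the space $\Hom^*(P,Q)$ is finite dimensional and is dual to $\Hom^{d-*}(Q,P)$, where $\dim X=2d$; see \cite[Section 12j]{book}.
\item\label{F3} (K\"unneth theorem.) The product branes span a subcategory of $\cF(X_0\times X_1)$ quasi-equivalent to $\cF(X_0)\otimes\cF(X_1)$, compatibly with graded symplectomorphisms of the factors \cite{AS}; see also \cite{fukaya}.
\item\label{F4} $D^\pi\cF(T^2(A))\simeq D^b(E)$ for an elliptic curve $E$ over $\Lambda$. The circles $\{p=\mathrm{const}\}$ correspond to skyscraper sheaves \cite{AS}.
\item\label{F5} For Lagrangian spheres $V,L$ in a $K3$ surface, $\tau_V(L)$ is isomorphic to the spherical twist of $L$ along $V$ \cite[Section 9]{quartic}; see also \cite{oh,SS}.
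\end{enumerate}
Theorem \ref{thm:undecidable} uses only \ref{F1}, \ref{F5}, and the cohomological version of \ref{F3}, which comes from choosing split perturbation data.

\subsection{Locality}
Let $N$ be the product of a $K3$ surface with a torus $T^{2k}$, $k\geq0$. Put $X=T^2(A)\times N$, where $A>2$. Let $C\subset T^2(A)$ be the circle $\{p=0\}$, and let $\cB\subset\cF(X)$ be the full subcategory of product branes $C\times L$.

\begin{lem}\label{lem:local}
Let $G$ be a graded symplectomorphism of $X$ whose underlying map is the identity on $K$. Then $G|_\cB$ is isomorphic to a shift of the inclusion $\cB\to\cF(X)$.
\end{lem}
\begin{proof}
Since $K$ is connected, after a shift we may assume that the grading of $G$ is trivial on $K$. An object of $G(\cB)$ then differs from the corresponding object of $\cB$ only by its almost complex structure outside $K$.

For these two families of objects, use perturbation data whose Hamiltonian terms are supported in $\{|p|<1/2\}$, and for which the projection to $T^2(A)$ is holomorphic over $\{1/2<|p|<1\}$. We claim that every Floer polygon $u$ lies in $\{|p|\leq1/2\}$.

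Lift $u$ to $Z\times N$ so that its boundary and its asymptotic chords lie in $\{|p|<1/2\}$, and let $v$ be its projection to $Z$. Over the connected set $\{p>1/2\}$, the map $v$ is proper. Its degree there is zero, because its image is bounded. Over the annulus $R=\{1/2<p<1\}$, it is holomorphic. It cannot be constant on a component of $v^{-1}(R)$, as that component would be open and closed in the domain. So if $v^{-1}(R)$ were nonempty, the open mapping theorem would force the degree to be positive. The same argument applies to $\{-1<p<-1/2\}$, and the claim follows by connectedness.

Thus the $A_\infty$-operations depend only on the data over $K$, and regularity can be achieved within our class of data. Choose regular data for $\cB$, and transport them by $G$ to $G(\cB)$. For tuples involving both families, use the same data over $K$, extended consistently over $X\setminus K$. All moduli spaces are then those of $\cB$. The resulting category is $\cB$ with each object duplicated, and $G$ sends each object and morphism to its duplicate. This functor is isomorphic to the inclusion.
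\end{proof}

\begin{prop}\label{prop:detect}
Let $\phi$ be a graded symplectomorphism of a symplectic $K3$ surface $M$. If $[\phi\times1]$ is trivial in $\St(M\times T^{2k})$, there is an integer $l$ such that $\phi(L)\cong L[l]$ for every brane $L$ in $M$.
\end{prop}
\begin{proof}
There is a compactly supported Hamiltonian diffeomorphism $h$ of $Z\times M\times T^{2k}$ such that $h\circ(1\times\phi\times1)$ is the identity on $K$. For large $A$, it descends to $X$. Let $T^k\subset T^{2k}$ be a linear Lagrangian torus. By Lemma \ref{lem:local} and \ref{F1},
\begin{equation}\label{eq:productiso}
C\times\phi(L)\times T^k\cong(C\times L\times T^k)[l],
\end{equation}
with $l$ independent of $L$. The Floer cohomology between products of this kind is $H^*(T^{k+1};\Lambda)\otimes HF^*(\cdot,\cdot)$, compatibly with composition. Apply the augmentation $H^*(T^{k+1};\Lambda)\to\Lambda$ to the isomorphism (\ref{eq:productiso}) and to its inverse. This gives an isomorphism $\phi(L)\cong L[l]$.
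\end{proof}

\subsection{Removing the circle}
We say that a K\"ahler $K3$ surface $M$ \textbf{has a mirror} if it contains a Lagrangian sphere, and there is an equivalence of enhanced categories $D^\pi\cF(M)\simeq D^b(Y)$ with $Y$ a projective $K3$ surface over $\Lambda$.

\begin{prop}\label{prop:equivalence}
Suppose $M$ and $M'$ have mirrors, and suppose $e\in\St(M,M')$ conjugates $[\phi_i]$ to $[\phi_i']$ for $i=1,\dots,r$. Then there is an exact equivalence $f:D^\pi\cF(M)\to D^\pi\cF(M')$ such that $f\phi_i$ and $\phi_i'f$ are isomorphic up to shift for each $i$.
\end{prop}
\begin{proof}
Choose a representative of $e$, and compactly supported Hamiltonian diffeomorphisms $h_i$ with
\begin{equation}\label{eq:relation}
h_i\,e\,(1\times\phi_i)=(1\times\phi_i')\,e\qquad\text{near }K.
\end{equation}
Take $A$ so large that $e(K)$ and the supports of the $h_i$ lie in $\{|p|<A/2\}$, and that Proposition \ref{prop:wrap} applies with $\phi=\phi'=1$. We obtain a marked symplectomorphism
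\[
\bar e:X=T^2(A)\times M\longrightarrow X'=T^2(A)\times M',
\]
and (\ref{eq:relation}) holds on $K\subset X$ with $\bar e$ in place of $e$.

\emph{Step 1: $\bar e$ can be graded.}
Every Hamiltonian loop on $X$ has Maslov index zero. Indeed, by \cite{pi1} it determines an invertible element of quantum cohomology whose degree is, up to sign, twice that index; and since $c_1(X)=0$, quantum cohomology lies in nonnegative degrees.

Let $R$ and $R'$ be the loops of translations of $X$ and $X'$ along the same coordinate circle of $T^2(A)$. They preserve the trivializations of the canonical bundles. Since $\bar e$ is marked, $\bar e^{-1}R'\bar e$ has the same flux as $R$. So the two loops differ, up to homotopy, by a Hamiltonian loop \cite[Chapter 10]{MS}. Thus $\bar e^{-1}R'\bar e$ has Maslov index zero for the trivialization of $X$. It also has Maslov index zero for the trivialization pulled back from $X'$. The ratio of these trivializations therefore has degree zero along its orbits. The orbits for the two coordinate circles generate $\pi_1(X)$, so the trivializations are homotopic.

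\emph{Step 2: $\bar e$ preserves the category generated by products.}
Let $\cP\subset D^\pi\cF(X)$ and $\cP'\subset D^\pi\cF(X')$ be split generated by the product branes. By \ref{F3} and \ref{F4},
\[
\cP\simeq D^b(E\times Y),\qquad\cP'\simeq D^b(E\times Y').
\]
These categories are saturated \cite{BvdB}, hence admissible. By \ref{F2} their left and right orthogonals agree, so they are orthogonal direct summands. They are indecomposable, since the varieties are connected \cite[Proposition 3.10]{FM}. Two indecomposable orthogonal summands of a category are either equal or mutually orthogonal. It therefore suffices to show that $\bar e(\cP)$ is not orthogonal to $\cP'$.

The map $e$ induces an isomorphism $H_2(M)\to H_2(M')$ preserving symplectic areas. It is an isometry, because $e$ preserves $[d\theta]$ and the class of a level set of $p$. Let $L\subset M$ be a Lagrangian sphere. The image of $[L]$ has square $-2$ and area zero. In a K\"ahler $K3$ surface, every such class is represented by a Lagrangian sphere $L'$, namely a vanishing cycle \cite[Section 3.2]{SS}. Cap product with $[d\theta]$ identifies $H_3(Z\times M)$ with $H_2(M)$, so $\bar e(C\times L)$ is homologous to $C\times L'$. Its intersection number with $\{\theta=0\}\times L'$ is $\pm2$, and hence their Floer cohomology is nonzero. We conclude that $\bar e$ induces an equivalence
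\[
\Psi:D^b(E\times Y)\to D^b(E\times Y').
\]

\emph{Step 3: construction of $f$.}
Let $C$ correspond to $\Om_x$, $x\in E$. By Orlov's theorem \cite[Theorem 5.14]{FM}, $\Psi$ is a Fourier--Mukai functor. The functor $\Psi(\Om_x\boxtimes\cdot)$ then has a kernel $\cK\in D^b(Y\times E\times Y')$, which is the image of the simple sheaf $\Om_x\boxtimes\Om_{\Delta_Y}$ under the equivalence $1\boxtimes\Psi$. In particular,
\begin{equation}\label{eq:simple}
\Hom^0(\cK,\cK)=\Lambda.
\end{equation}
Let $x_1\in E$ correspond to the circle $\{p=A/2\}$. Every $\bar e(C\times L)$ is disjoint from every $\{p=A/2\}\times L'$. Since branes split generate $D^b(Y)$ and $D^b(Y')$, the derived restriction of $\cK$ to the fiber over $x_1$ vanishes. Hence $\cK$ is supported over a finite subset of $E$. By (\ref{eq:simple}), this subset is a single point $x'$.

Use a local parameter $z$ at $x'$ to regard $\cK$ as a complex on $Y\times\mathbb A^1\times Y'$, supported over $0$. Multiplication by $z$ is a nilpotent endomorphism $z_\cK$ of $\cK$, so it vanishes by (\ref{eq:simple}). Let $\pi$ be the projection to $Y\times Y'$. The standard resolution of a $\Lambda[z]$-module gives an exact triangle
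\[
\pi^*\pi_*\cK\xrightarrow{\ z-\pi^*\pi_*(z_\cK)\ }\pi^*\pi_*\cK\longrightarrow\cK.
\]
Therefore $\cK\cong\Om_{x'}\boxtimes\pi_*\cK$. If $f$ is the functor with kernel $\pi_*\cK$, then
\begin{equation}\label{eq:intertwine}
\Psi(\Om_x\boxtimes\cdot)\cong\Om_{x'}\boxtimes f(\cdot).
\end{equation}

\emph{Step 4: conclusion.}
Pushforward to $Y$ is a left inverse of $\Om_x\boxtimes(\cdot)$. So the left side of (\ref{eq:intertwine}) is faithful, and hence so is $f$. Exterior product with a skyscraper sheaf on $E$ doubles the total dimension of every $\Hom^*$. Thus $f$ preserves these dimensions, and it is fully faithful. A fully faithful Fourier--Mukai functor between $K3$ surfaces is an equivalence \cite[Proposition 7.6]{FM}.

Apply Lemma \ref{lem:local} to $\bar e^{-1}(1\times\phi_i')^{-1}h_i\,\bar e\,(1\times\phi_i)$, which is the identity on $K$. Using \ref{F1} and \ref{F3}, we find that
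\[
\Psi(\Om_x\boxtimes\phi_i(\cdot))\cong(1\boxtimes\phi_i')\Psi(\Om_x\boxtimes\cdot)
\]
up to shift. By (\ref{eq:intertwine}), this says $\Om_{x'}\boxtimes f\phi_i\cong\Om_{x'}\boxtimes\phi_i'f$ up to shift. Pushing forward to $Y'$ finishes the proof.
\end{proof}

\section{Symplectic forms on the product of a surface and a $K3$ surface}\label{sec:applications}

\subsection{Undecidability}
Let $M$ be a symplectic $K3$ surface containing an $A_5$-chain $V_1,\dots,V_5$ of Lagrangian spheres. This means that consecutive spheres meet transversally in one point and the other pairs are disjoint. One can take a smoothing of a quartic with an $A_5$-singularity; see \cite{lectures}.

Let $\sigma_1,\dots,\sigma_5$ be the standard generators of the braid group $B_6$. We need the faithfulness theorem of Seidel and Thomas \cite[Theorem 2.18 and Section 4]{ST}: when $B_6$ acts by twists along an $A_5$-chain of $2$-spherical objects, every nontrivial braid changes the isomorphism class of some object of the chain. The endomorphism algebra of such a chain is intrinsically formal, so this applies in $D^\pi\cF(M)$.

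Consider the subgroup
\[
\mathsf F_2\times\mathsf F_2=\langle\sigma_1^2,\sigma_2^2\rangle\times\langle\sigma_4^2,\sigma_5^2\rangle\subset B_3\times B_3\subset B_6.
\]
Choose the twists along $V_1,V_2$ and those along $V_4,V_5$ to have disjoint supports. Then $\sigma_i^2\mapsto\tau_{V_i}^2$ defines a homomorphism $\mathsf F_2\times\mathsf F_2\to\Symp(M)$.

\begin{lem}\label{lem:faithful}
For every $k\geq0$, the induced homomorphism $\mathsf F_2\times\mathsf F_2\to\St(M\times T^{2k})$ is injective.
\end{lem}
\begin{proof}
Let $\beta\neq1$ lie in the kernel. The group has trivial center, so $\beta$ fails to commute with some element $\sigma$. By Proposition \ref{prop:detect}, $\beta$ acts on isomorphism classes of branes as a fixed shift. Hence the nontrivial braid $\beta\sigma\beta^{-1}\sigma^{-1}$ fixes the isomorphism class of each $V_i$. By \ref{F5}, this contradicts the faithfulness theorem.
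\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:undecidable}]
The Adian--Rabin construction \cite[Section 3]{miller} gives fixed integers $r\geq2$ and $m$, and a computable sequence of presentations
\[
Q_j=\langle x_1,\dots,x_r\mid R_{j1},\dots,R_{jm}\rangle,
\]
such that no algorithm decides whether $Q_j$ is trivial. Embed $\mathsf F_r$ in $\mathsf F_2$, and put $G=\mathsf F_r\times\mathsf F_r\subset\mathsf F_2\times\mathsf F_2$. Following Mihailova \cite{mihailova}, consider the fiber product
\begin{equation}
H_j=\{(u,v)\in G:\ u=v\text{ in }Q_j\}.
\end{equation}
It is generated by the $r+m$ elements $(x_i,x_i)$ and $(R_{jl},1)$.

Put $g=(r+m)+2r$. Let $\Sigma$ be the boundary of a handlebody of genus $g$, so that there is a surjection $\pi_1(\Sigma)\to\mathsf F_g$. Every $g$-tuple in $G$ defines a homomorphism
\[
\pi_1(\Sigma)\to\mathsf F_g\to G\to\Symp(M).
\]
Let $\rho_j$ correspond to the $r+m$ generators of $H_j$, followed by $2r$ identity elements. Let $\rho_*$ correspond to $r+m$ identity elements, followed by the $2r$ standard generators of $G$. Assertion (1) holds by construction, and (2) follows from Lemma \ref{lem:fake}. For the remaining assertions we show that, for each $k\geq0$,
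\begin{equation}\label{eq:reduction}
X_{\rho_j}\times T^{2k}\text{ is symplectomorphic to }X_{\rho_*}\times T^{2k}\iff Q_j=1.
\end{equation}

Suppose $Q_j=1$, so that $H_j=G$. Multiplying by the first $r+m$ entries of the tuple, we can turn its last $2r$ entries into the standard generators of $G$. Multiplying by these, we can then turn the first $r+m$ entries into the identity. So the two tuples are related by Nielsen moves. Each such move is induced by a handle slide, which is an orientation preserving diffeomorphism of the handlebody. Lemma \ref{lem:moser}(2) gives the symplectomorphism.

Conversely, suppose there is a symplectomorphism. Regard both sides as flat bundles with fiber $M\times T^{2k}$. Their fundamental group is $\pi_1(\Sigma)\times\Z^{2k}$, which has center $\Z^{2k}$ since $g\geq2$. So the symplectomorphism covers an automorphism of $\pi_1(\Sigma)$. By Theorem \ref{thm:rigidity}, the images of the two monodromies in $\St(M\times T^{2k})$ are conjugate. By Lemma \ref{lem:faithful}, $H_j$ is isomorphic to $G$.

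The group $G$ is generated by elements with nonabelian centralizer, so the same holds for $H_j$. If $u$ and $v$ are both nontrivial, the centralizer of $(u,v)$ is abelian. Thus every element of $H_j$ with nonabelian centralizer has a trivial coordinate, and it lies in the kernel of the surjection $H_j\to Q_j$. Hence $Q_j=1$, which proves (\ref{eq:reduction}).
\end{proof}

\subsection{A complete classification}
Now let $M$ be as in Theorem \ref{thm:k3}. We use the following results of \cite{SS}, which are summarized in Section 1.3 of that paper.
\begin{itemize}
\item $M$ has a mirror $Y$ of Picard rank one.
\item The composite
\begin{equation}\label{eq:SS}
\Gamma\to\pi_0\Symp(M)\to\Auteq_{CY}D^b(Y)/[2]
\end{equation}
is an isomorphism. Here $\Auteq_{CY}$ is the group of autoequivalences preserving the class of the holomorphic volume form.
\item The normal subgroup $\Gamma_0$ is the fundamental group of the complement of an infinite discrete set in the upper half plane. The monodromy around each puncture is a squared Dehn twist \cite[Section 3.2]{SS}.
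\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:k3}]
The image of $\rho$ involves only finitely many elements of the basis of $\Gamma_0$. So $X_\rho$ is a fake product by Lemma \ref{lem:fake}.

We next show that stable conjugacy agrees with conjugacy in $\Gamma$. Regard $Y$ as a complex $K3$ surface by means of a field isomorphism $\Lambda\cong\C$. Its transcendental lattice has odd rank, so its only Hodge isometries are $\pm1$ \cite[Chapter 3]{K3}. The shift $[1]$ acts on it by $-1$. Hence (\ref{eq:SS}) identifies $\Gamma$ with the full group $\Auteq D^b(Y)/[1]$. By Proposition \ref{prop:equivalence}, two finite tuples in $\Gamma$ that are simultaneously conjugate in $\St(M)$ are therefore simultaneously conjugate in $\Gamma$.

Suppose $X_\rho$ and $X_{\rho'}$ are symplectomorphic. Theorem \ref{thm:rigidity} gives an orientation preserving $\alpha$ such that $\rho$ and $\rho'\circ\alpha$ are conjugate in $\St(M)$. Applying the preceding paragraph to generators of $\pi_1(\Sigma)$, we obtain $c\in\Gamma$ with $\rho'\circ\alpha=c\rho c^{-1}$.

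Conversely, assume this relation. Let $\lambda:\Gamma_0\to\Symp(M)$ be the chosen lift, and let $\tilde c\in\Symp(M)$ represent $c$. The homomorphisms $y\mapsto\tilde c\lambda(y)\tilde c^{-1}$ and $y\mapsto\lambda(cyc^{-1})$ take isotopic values on each basis element of $\Gamma_0$. Their restrictions to a finitely generated free factor containing the image of $\rho$ are therefore joined by a smooth path of homomorphisms. The three parts of Lemma \ref{lem:moser} now give a symplectomorphism from $X_\rho$ to $X_{\rho'}$.

Finally, let $\phi,\phi'$ have infinite order in $\Gamma$. If their mapping tori are symplectomorphic, the same argument shows that the infinite cyclic groups they generate are conjugate in $\Gamma$. So $\phi'$ is conjugate to $\phi^{\pm1}$. The converse follows from Lemma \ref{lem:moser}.
\end{proof}

\end{document}
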